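\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{rmks}[thm]{Remarks}
\newtheorem{notat}[thm]{Notation}
\newtheorem{ex}[thm]{Example}

\newcommand{\A}{{\mathcal A}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ord}{ord}
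\DeclareMathOperator{\Br}{Br}

\title{Rational connectedness via monomial degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that rational connectedness of a complex variety can be read off a
monomial degeneration, provided that the limit is reduced and Gorenstein in
codimension one. First, a prime ideal with an initial ideal of this kind
always defines a rationally connected variety, however singular it is. This
applies whenever the initial ideal is the Stanley-Reisner ideal of a ball, a
sphere, or a pseudomanifold. Second, suppose that a smooth projective variety
degenerates, in an arbitrary flat family, to the Stanley-Reisner scheme of a
pseudomanifold $\Delta$, with or without boundary. We prove that its maximal
rationally connected quotient has Kodaira dimension zero, and that the
dimension of this quotient is the largest degree in which a finite cover of
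$\Delta$ has rational cohomology. In particular, every smooth variety that
degenerates to a ball is rationally connected. The proofs combine a lemma on
limits of differential forms with a Hilbert function computation.
\end{abstract}

\maketitle

\section*{Introduction}

A squarefree initial ideal replaces a variety by a simplicial complex. For
varieties cut out by minors or pfaffians these complexes are well understood.
Gorla, Migliore, and Nagel~\cite{GMN} used liaison to compute the initial
ideals of mixed ladder determinantal, symmetric, and pfaffian ideals, and to
show that their complexes are vertex decomposable. For Schubert determinantal
ideals, Knutson and Miller~\cite{KM04,KM05} found shellable balls and spheres.
In all these cases one starts from a variety whose geometry is known. One may
ask, conversely, what the complex says about the geometry of a variety of
which nothing else is known.

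For cohomological invariants there are good answers. Conca and
Varbaro~\cite{CV} proved that a squarefree Gr\"obner degeneration preserves
the Hilbert functions of local cohomology. Constantinescu, De Negri, and
Varbaro~\cite{CDV} conjectured that a smooth projective variety with a
squarefree initial ideal is arithmetically Cohen-Macaulay with negative
$a$-invariant. This was proved for curves in~\cite{HTVW}, and in characteristic
zero by Ramkumar~\cite{Ra}, who showed that $H^i(X,\OO_X)=0$ for $i>0$ whenever
$X$ has a squarefree initial ideal and rational singularities. Such a vanishing
does not produce rational curves: it holds for Enriques surfaces, and for many
varieties of general type.

On the side of birational geometry, de Fernex, Koll\'ar, and Xu~\cite{dFKX}
proved that a semistable degeneration of rationally connected varieties has a
contractible dual complex. Koll\'ar and Xu~\cite{KX} related rational
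connectedness to the dual complex of a log Calabi-Yau pair. Smoothings of
Stanley-Reisner schemes of closed manifolds, and of cones over spheres, are
studied in~\cite{AC} and~\cite{CI}. All of this work concerns situations with a
$\QQ$-Cartier (log) canonical divisor. The Stanley-Reisner scheme of a ball is
rarely $\QQ$-Gorenstein, and neither is the total space of a degeneration to
it.

In this paper we only assume that the limit is reduced and Gorenstein in
codimension one. For a pure simplicial complex, this means that each face of
codimension one lies in at most two facets. We prove two theorems. By
Theorem~\ref{gb}, {\em a prime ideal with an initial ideal of this kind defines
a rationally connected variety}. The ideal need not be homogeneous, and there
is no hypothesis on the singularities or on the term-order.
Theorem~\ref{smooth} treats a smooth variety $X$ which degenerates, in any flat
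family, to the Stanley-Reisner scheme of such a complex $\Delta$. It computes
the dimension of the maximal rationally connected quotient of $X$ from the
topology of $\Delta$, and shows that this quotient has Kodaira dimension zero.
As a consequence, {\em $X$ is rationally connected if and only if $\Delta$ is
$\QQ$-acyclic and $H_1(\Delta,\ZZ)=0$}.

Both proofs start from a tensor on the general fiber, which we rescale until
its limit is non-zero. Measuring forms along the components of a special fiber
is the idea behind the weight functions of Kontsevich and Soibelman
(see~\cite{MN}). In our setting the limit lives on affine spaces, so it is
controlled by what happens in codimension one. To pass from codimension one to
the whole complex we compare Hilbert functions. This step is modeled on the
main lemma of~\cite{GMN}, and on Koll\'ar's numerical criteria for a sheaf in a
family to be invertible~\cite{Ko15}.

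Section~\ref{main} contains the lemma on limits of tensors
(Lemma~\ref{limit}), and Section~\ref{simple} illustrates it on curves. The two
theorems are proved in Sections~\ref{gb_sect} and~\ref{smooth_sect}, which are
independent of each other. The examples in the appendix show that
Theorem~\ref{gb} fails without the Gorenstein hypothesis, and that its
conclusion cannot be improved to stable rationality. Our methods are confined
to characteristic zero, and they leave open the case in which three facets are
allowed to meet in codimension one.

\section{Nodal degenerations and differential forms}\label{main}

We work over $\CC$ and let $R=\CC[x_1,\ldots,x_n]$. A variety is
{\bf rationally connected} if two general points of a smooth projective model
of it lie on a rational curve. We use the following facts.

\begin{thm}[\cite{Ko96}, IV.3 and IV.5; \cite{GHS}; \cite{BDPP}]\label{mrc}
Let $X$ be a smooth projective variety. There is a dominant rational map
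$X\dashrightarrow Z$ to a smooth projective variety which is not uniruled,
whose general fibers are proper and rationally connected. The variety $Z$ is
unique up to birational equivalence, and it is a point if and only if $X$ is
rationally connected. The divisor $K_Z$ is pseudo-effective.
\end{thm}

We call $Z$ the {\bf MRC quotient} of $X$.

\begin{notat}
For $F\subseteq\{1,\ldots,n\}$ we write $\CC[x_F]=\CC[x_l\mid l\in F]$,
$\Aff^F=\Spec\CC[x_F]$, and $P_F=(x_l\mid l\notin F)$. We let
$\omega_l=dx_l/x_l$. For a simplicial complex $\Delta$, we denote by
$\CC[\Delta]=R/I_\Delta$ its Stanley-Reisner ring, and we let
$X_\Delta=\Proj\CC[\Delta]$.
\end{notat}

\begin{defn}
Let $\Delta$ be a pure complex whose facets have $d$ elements. A {\bf ridge}
is a face with $d-1$ elements. We call $\Delta$ {\bf non-branching} if each
ridge lies in at most two facets. A ridge which lies in two facets is
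{\bf interior}, and the two facets are {\bf adjacent}.
\end{defn}

Every pseudomanifold, with or without boundary, is non-branching. Recall that
an ideal $J$ is $G_1$ if the localizations of $R/J$ at its primes of height at
most one are Gorenstein.

\begin{rmk}\label{g1}
Let $J$ be a monomial ideal such that $R/J$ is equidimensional of dimension
$d$, and write $\sqrt J=I_\Delta$. Assume that $J$ is generically reduced and
$G_1$. Then $R/J$ is reduced at all primes of height at most one, so
$\Spec R/J$ agrees with $\Spec\CC[\Delta]$ outside a closed set of dimension at
most $d-2$. If a ridge $G$ lies in $r$ facets, then $\CC[\Delta]_{P_G}$ is the
local ring of $r$ coordinate axes over $\CC(x_G)$. This ring is Gorenstein
exactly when $r\leq 2$. Hence $\Delta$ is non-branching. Conversely,
$I_\Delta$ is $G_1$ for every non-branching $\Delta$.
\end{rmk}

\begin{defn}\label{nodal}
Let $V$ be the local ring of a point on a smooth curve, with uniformizer $t$
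and fraction field $K$. Let $\Delta$ be a non-branching complex whose facets
have $d\geq1$ elements. A {\bf nodal degeneration} to $\Delta$ is a quotient
$\A$ of $V[x_1,\ldots,x_n]$, flat over $V$, such that $\Spec\A/t\A$ agrees with
$\Spec\CC[\Delta]$ outside a closed set of dimension at most $d-2$.
\end{defn}

We first show that the vector fields $x_l\partial_l$ of a facet lift at the
generic point of an interior ridge. If $i\in F$, we call a derivation of
$\CC[x_F]_{(x_i)}$ {\bf logarithmic} if it preserves the maximal ideal. The
logarithmic derivations form a free module with basis $x_l\partial_l$,
$l\in F$.

\begin{lemma}\label{lift}
Let $\A$ be a nodal degeneration to $\Delta$. Let $F=G\cup\{i\}$ and
$F'=G\cup\{j\}$ be adjacent facets, let $\kappa=\CC(x_G)$, and let $\OO$ be the
local ring of $\A$ at the generic point of $\Aff^G$. Every $V$-derivation of
$\OO$ induces logarithmic derivations of $\CC[x_F]_{(x_i)}$ and
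$\CC[x_{F'}]_{(x_j)}$. Moreover, there are $V$-derivations $\delta_l$ of $\OO$,
$l\in F$, and elements $c_g\in\kappa$, $g\in G$, such that
$$\delta_l\equiv x_l\partial_l\ \mbox{ on }F,\qquad
\delta_i\equiv -x_j\partial_j\ \mbox{ and }\
\delta_g\equiv x_g\partial_g+c_gx_j\partial_j\ \mbox{ on }F'.$$
The congruences are modulo $x_i$, respectively $x_j$, times the logarithmic
derivations.
\end{lemma}

\begin{proof}
The ring $\OO/t\OO$ is the localization of $\kappa[x_i,x_j]/(x_ix_j)$ at the
origin. Its derivations preserve the two minimal primes $(x_i)$ and $(x_j)$,
which proves the first claim.

The ring $\OO$ contains its residue field $\kappa$. So its completion is a
flat deformation of a node over $\kappa[[t]]$, and therefore
$$\widehat\OO=\kappa[[t,u,v]]/(uv-h),\qquad h\in t\kappa[[t]],$$
with $u\equiv x_i$ and $v\equiv x_j$ modulo $t$. Dividing $v$ by a unit of
$\kappa[[t]]$, we may assume that $h$ is zero or a power of $t$. After this
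change $v\equiv x_j/\gamma$ modulo $t$, for some $\gamma\in\kappa^*$.

Let $\hat\delta_i=u\partial_u-v\partial_v$. For $g\in G$, let $\hat\delta_g$
act as $x_g\partial_g$ on the coefficients of a power series in $t,u,v$. These
derivations kill $uv-h$ and $\CC[[t]]$, so they are $V$-derivations of
$\widehat\OO$. They satisfy the required congruences, with
$c_g=x_g\partial_g\gamma/\gamma$. Since $\Omega_{\OO/V}$ is finitely presented
and $\widehat\OO$ is flat over $\OO$, we have
$\Der_V(\OO,\widehat\OO)=\Der_V(\OO)\otimes_\OO\widehat\OO$. Choose
$\delta_l\in\Der_V(\OO)$ congruent to $\hat\delta_l$ modulo the maximal ideal
times this module. By the first claim, the $\delta_l$ satisfy the same
congruences.
\end{proof}

\begin{notat}\label{tensors}
Let $\A$ be a nodal degeneration. Let $\Y$ be an irreducible component of
$\Spec\A$, with its reduced structure, whose fiber over $K$ has dimension $d$.
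The components of the special fiber of $\Y$ have dimension $d$, so they are of
the form $\Aff^F$. We call these $F$ the {\bf facets of $\Y$}. At the generic
point of such an $\Aff^F$, the scheme $\Spec\A$ is smooth over $V$ and
coincides with $\Y$, and $t$ is a uniformizer.

A {\bf tensor} is an element $\tau$ of
$\Omega_{\CC(\Y)/K}^{\otimes m}$, for some $m$. We regard $p$-forms as
alternating tensors. The normalization of $\Y$ is smooth over $V$ at the
generic point of each of its prime divisors $E$. Hence the order of vanishing
$\ord_E(\tau)$ is defined, with respect to the lattice
$\Omega_{\OO_E/V}^{\otimes m}$. We call $\tau$ {\bf regular} if
$\ord_E(\tau)\geq0$ for all $E$. For a facet $F$ of $\Y$, we write $\ord_F$
for the order along $\Aff^F$. If $\tau$ is regular, its reduction modulo $t$
is a rational tensor $\tau_F$ on $\Aff^F$.
\end{notat}

The next lemma is the basis of all that follows.

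\begin{lemma}\label{limit}
Let $\tau$ be a regular tensor.
\begin{enumerate}
\item For each facet $F$ of $\Y$, the tensor $\tau_F$ is a linear combination
of the products $\omega_{l_1}\otimes\cdots\otimes\omega_{l_m}$, with
$l_1,\ldots,l_m\in F$, whose coefficients belong to $\CC[x_F]$.
\item Let $F=G\cup\{i\}$ and $F'=G\cup\{j\}$ be adjacent facets of $\Y$, and
assume that $\A$ is normal at the generic point of $\Aff^G$. Denote by
$\tau_F|_G$ and $\tau_{F'}|_G$ the expressions obtained by restricting the
coefficients in (1) to $\Aff^G$. Then $\tau_F|_G$ is obtained from
$\tau_{F'}|_G$ by the substitution
$$\omega_j\longmapsto-\omega_i+\sum_{g\in G}c_g\omega_g,$$
where the $c_g\in\CC(x_G)$ do not depend on $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The coefficients are rational functions on the affine space $\Aff^F$. It
suffices to show that they are regular at each point $\xi$ of codimension one.
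Assume first that $\xi$ is not the generic point of an interior ridge. Then the
special fiber is smooth at $\xi$, so $\Spec\A$ is smooth over $V$ at $\xi$.
Being regular in codimension one, $\tau$ is regular at $\xi$. Hence so is
$\tau_F$, and so are its coefficients, because $dx_l=x_l\omega_l$.

Now let $\xi$ be the generic point of an interior ridge $G=F\setminus\{i\}$.
Take $\OO$ and $\delta_l$ as in Lemma~\ref{lift}. In characteristic zero,
derivations preserve minimal primes, and by Seidenberg's theorem~\cite{Se} they
extend to the normalization of a Noetherian domain. Thus the $\delta_l$ act on
$\OO_{\Y,\xi}$ and on its normalization. The functions
\begin{equation}\label{pair}
\langle\tau,\delta_{l_1}\otimes\cdots\otimes\delta_{l_m}\rangle
\end{equation}
are then regular in codimension one on this normalization, so they are
integral over $\OO_{\Y,\xi}$. Their restrictions to $\Aff^F$ are integral over
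$\CC[x_F]_{(x_i)}$, hence they belong to this ring. The $\delta_l$ restrict to
a basis of the logarithmic derivations. So the values of $\tau_F$ on products
of the $x_l\partial_l$ belong to $\CC[x_F]_{(x_i)}$ as well. These values are
the coefficients of $\tau_F$.

(2) If $\OO$ is normal, the functions (\ref{pair}) belong to $\OO$. Their
classes in the residue field of $\OO$ can be computed on $F$ or on $F'$. The
congruences in Lemma~\ref{lift} give the claim.
\end{proof}

\section{A simple example: curves}\label{simple}

We show how Lemma~\ref{limit} is used in dimension one, where the result is
elementary. We begin by recalling the family attached to a term-order (see
\cite[Section~15.8]{Ei}).

\begin{notat}\label{family}
Let $I\subset R$ be an ideal, and let $in(I)$ be its initial ideal with respect
to a term-order. Choose positive integers $w_1,\ldots,w_n$ such that $in(I)$ is
the initial ideal for the weights $w$. Homogenize $I$ with respect to
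$\deg x_l=w_l$, using a new variable $t$ of degree one. The quotient $A$ of
$R[t]$ by the homogenized ideal is graded and flat over $\CC[t]$. Moreover
$$A/tA=R/in(I),\qquad A[t^{-1}]=(R/I)[t,t^{-1}],$$
where $R/I$ is the part of degree zero of $A[t^{-1}]$. We let $V=\CC[t]_{(t)}$
and $\A=A\otimes_{\CC[t]}V$.

An irreducible component $X$ of $\Spec R/I$ gives a component $\Y$ of
$\Spec\A$, with generic fiber $X\times\Spec\CC(t)$. The special fiber of $\Y$
is not empty, because $A$ is positively graded. A rational tensor on $X$ gives
a tensor on $\Y$, which is homogeneous of degree zero. If $R/I$ is
equidimensional, then so is $R/in(I)$. If in addition $in(I)$ is generically
reduced and $G_1$, then $\A$ is a nodal degeneration by Remark~\ref{g1}.
\end{notat}

\begin{prop}
Let $I$ be the prime ideal of an affine curve $X$. If $in(I)$ is generically
reduced and $G_1$, then $X$ is rational.
\end{prop}

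\begin{proof}
Otherwise the smooth projective model $Z$ of $X$ carries a regular $1$-form
$\tau\neq0$. It gives a regular tensor on $\Y$. Let $F$ be a facet. By
L\"uroth's theorem the line $\Aff^F$ does not dominate $Z$, so $\ord_F$ is
centered at a closed point of $Z$. A local parameter $\zeta$ at this point is
divisible by $t$ along $\Aff^F$. Since differentials are taken over $V$, so is
$d\zeta$. Therefore $e=\min_F\ord_F(\tau)$ is positive.

The tensor $t^{-e}\tau$ is regular, has degree $-e$, and is non-zero on some
facet. By Lemma~\ref{limit}, its coefficient there is a non-zero polynomial of
negative degree. This is absurd.
\end{proof}

\section{Varieties with a nodal initial ideal}\label{gb_sect}

In higher dimension the form $\tau$ is replaced by a twisted pluricanonical
form on the MRC quotient. The poles introduced by the twist are small compared
with the vanishing along the facets.

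\begin{thm}\label{gb}
Let $I\subset R$ be an ideal, not necessarily homogeneous, such that $R/I$ is
equidimensional. Assume that $in(I)$ is generically reduced and $G_1$ for some
term-order. Then every irreducible component of $\Spec R/I$ is rationally
connected.

In particular, a prime ideal defines a rationally connected variety if one of
its initial ideals is the Stanley-Reisner ideal of a non-branching complex.
\end{thm}

\begin{proof}
Let $X$ be a component, and let $\Y$ be as in Notation~\ref{family}. Assume
that $X$ is not rationally connected. By Theorem~\ref{mrc} there is a dominant
rational map $\pi:X\dashrightarrow Z$, where $Z$ is smooth, projective, of
dimension $p>0$, and not uniruled. Fix an effective ample divisor $B$ on $Z$.

Let $E$ be a prime divisor of the normalization of $\Y$. Since $Z$ is proper,
$\pi$ induces a morphism $\Spec\OO_E\to Z$. Let $z_E$ be the image of the
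closed point, and let $b_E\geq0$ be the order along $E$ of a local equation of
$B$ at $z_E$. Among the divisors $E$ which are not contained in the special
fiber, those with $b_E>0$ come from finitely many prime divisors of the
normalization of $X$. So we can choose $0\neq g\in\CC[X]$ such that
\begin{equation}\label{horizontal}
\ord_E(g)\geq b_E\quad\mbox{for every $E$ not contained in the special fiber.}
\end{equation}
For a facet $F$ of $\Y$, write $z_F$ and $b_F$ for the data attached to
$E=\Aff^F$. Choose a positive integer $c$ such that $c>b_F-\ord_F(g)$ for all
facets $F$ of $\Y$.

The divisor $cK_Z+B$ is big, since $K_Z$ is pseudo-effective. Hence for some
$j>0$ there is a non-zero section
$$s\in H^0(Z,jcK_Z+jB).$$
We view $s$ as a rational section of $(\Omega_Z^p)^{\otimes jc}$, with poles
bounded by $jB$. Then $\tau=g^j\pi^*s$ is a non-zero tensor of degree zero on
$\Y$. For every $E$ we have $\ord_E(\pi^*s)\geq-jb_E$. By (\ref{horizontal}),
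$\tau$ has no poles outside the special fiber.

Let now $F$ be a facet of $\Y$. The point $z_F$ is not the generic point of
$Z$. Otherwise $\CC(Z)$ would embed in the residue field $\CC(x_F)$, and $Z$
would be unirational. Hence there are functions $\zeta_1,\ldots,\zeta_p$,
regular at $z_F$, such that $\zeta_1$ vanishes at $z_F$ and
$d\zeta_1\wedge\cdots\wedge d\zeta_p$ generates $\Omega^p_Z$ at $z_F$. In the
local ring of $\Y$ along $\Aff^F$ we can write $\zeta_1=tu$. Since
differentials are taken over $V$, we get $d\zeta_1=t\,du$. It follows that
$\ord_F(\pi^*s)\geq jc-jb_F$. Therefore
$$\ord_F(\tau)\geq j\bigl(c-b_F+\ord_F(g)\bigr)>0.$$

Let $e>0$ be the minimum of $\ord_F(\tau)$ over the facets of $\Y$, and let $F$
be a facet where it is attained. The tensor $t^{-e}\tau$ is regular and
homogeneous of degree $-e$. Thus $(t^{-e}\tau)_F$ is non-zero and homogeneous
of degree $-e$. The forms $\omega_l$ have degree zero. So by
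Lemma~\ref{limit}~(1) the coefficients of $(t^{-e}\tau)_F$ are polynomials of
degree $-e$, not all zero. Since the variables have positive degrees, this is
a contradiction.
\end{proof}

\begin{rmks}
\begin{enumerate}
\item If $I$ is homogeneous, the components of $\Proj R/I$ are rationally
connected too, being dominated by their cones.
\item It follows that any smooth projective model $\tilde X$ of a component is
simply connected, and satisfies $CH_0(\tilde X)=\ZZ$ and
$H^0(\tilde X,\Omega^{\otimes m})=0$ for all $m>0$. In particular
$H^i(\tilde X,\OO)=0$ for $i>0$. Ramkumar's theorem~\cite{Ra} gives this last
vanishing for all squarefree initial ideals, but it assumes rational
singularities. So neither result contains the other.
\item The hypothesis holds for a complete intersection generated by
polynomials whose initial terms are squarefree and pairwise coprime. Hence, if
two ideals are linked by such a complete intersection, all the components of
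both are rationally connected.
\item It matters that the family comes from a term-order: a smooth plane cubic
degenerates to a triangle. The next section describes what happens in an
arbitrary family.
\end{enumerate}
\end{rmks}

\section{Smoothings of Stanley-Reisner schemes}\label{smooth_sect}

In this section we drop the assumption that the degeneration comes from a
term-order, and assume instead that the general fiber is smooth.

\begin{defn}
Let $\Delta$ be a complex of positive dimension. Let
$\X\subset\PP^{n-1}\times C$ be a closed subscheme, flat over a smooth
connected curve $C$. Assume that the fiber over $0\in C$ is $X_\Delta$, and
that the general fiber is smooth and connected. We call a very general fiber
of $\X$ a {\bf smoothing} of $\Delta$.
\end{defn}

A very general fiber is isomorphic, as an abstract scheme, to the geometric
generic fiber. We pass freely from one to the other. Replacing $C$ by a finite
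cover changes neither the special fiber nor the smoothing.

\begin{notat}
We denote by $\rho(\Delta)$ the largest $q$ such that
$H^q(\Delta',\QQ)\neq0$ for some finite unramified cover $\Delta'$ of $\Delta$.
\end{notat}

Stanley-Reisner schemes have Du Bois singularities (see, e.g.,
\cite[Section~3]{Ra}). This allows us to apply the first of the following two
results.

\begin{thm}[\cite{DB}, Th\'eor\`eme~4.6; \cite{KK}, Section~7]\label{dubois}
Consider a flat projective family over a smooth connected curve, whose fibers
have Du Bois singularities. Then the numbers $h^q(\OO)$ are the same for all
fibers. If one fiber is Cohen-Macaulay, then all fibers are.
\end{thm}

\begin{thm}[\cite{Na}, Chapter~V, Section~4]\label{nakayama}
Let $Z$ be a smooth projective variety with $K_Z$ pseudo-effective. Assume
that $h^0(Z,mK_Z+B)$ is bounded as a function of $m\geq0$, for every ample
divisor $B$. Then $Z$ has Kodaira dimension zero.
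\end{thm}

The following is the main result of this section.

\begin{thm}\label{smooth}
Let $X$ be a smoothing of a non-branching complex $\Delta$, and let $Z$ be the
MRC quotient of $X$. Then $Z$ has Kodaira dimension zero, and
$$\dim Z=\rho(\Delta).$$
Moreover, $\rho(\Delta)$ is attained on a cyclic cover of $\Delta$.
\end{thm}

\begin{proof}
Let $p=\dim Z$ and $\dim X=d-1$, so that the facets of $\Delta$ have $d\geq2$
elements. Let $H$ be the hyperplane class.

\smallskip
{\em Step 1: $\rho(\Delta)\leq p$.} A finite unramified cover
$\Delta'\to\Delta$ induces a finite \'etale cover $X_{\Delta'}\to X_\Delta$,
which is trivial over each chart $x_v\neq0$. By proper base change, this cover
extends to $\X$ over an \'etale neighborhood of $0$. We obtain a finite
\'etale cover $X'\to X$. By Theorem~\ref{dubois} and Hodge symmetry,
$$\dim H^q(\Delta',\CC)=h^q(X_{\Delta'},\OO)=h^q(X',\OO)=h^0(X',\Omega^q).$$
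Through a general point of $X$ there is a very free rational curve in a fiber
of $X\dashrightarrow Z$. On such a curve, $T_X$ is the direct sum of an ample
bundle and a trivial bundle of rank $p$. These curves lift to $X'$ and cover a
dense subset of it. Hence $H^0(X',\Omega^q)=0$ for $q>p$.

This proves the theorem if $p=0$. From now on we assume that $p>0$.

\smallskip
{\em Step 2: a module of forms and its limit.} Let
$M\subset\Omega^p_X$ be the saturation of the pull-back of $\Omega_Z^p$. It is
a line bundle, since $X$ is smooth. The map to $Z$ is defined in codimension
one, and $M$ is the pull-back of $K_Z$ plus an effective divisor. So $M$ is
pseudo-effective.

After a finite base change, $X$ and $M$ are defined over the function field $K$
of $C$. Let $V=\OO_{C,0}$, and let $\A$ be the image of $V[x_1,\ldots,x_n]$ in
the homogeneous coordinate ring of $X$ over $K$. Then $\A$ is a graded domain,
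flat over $V$, and $\Proj\A$ is the restriction of $\X$ to $\Spec V$. The
special fiber of $\Y=\Spec\A$ agrees with $\Spec\CC[\Delta]$ outside the
origin. So $\A$ is a nodal degeneration to $\Delta$. Away from the locus
$x_1=\cdots=x_n=0$, its generic fiber is smooth and its special fiber is
reduced. Hence $\A$ is normal there.

A section of $M(k)\subset\Omega_X^p(k)$ defines a homogeneous $p$-form of
degree $k$ on $\Y$. Let $\N_k\subset H^0(X,M(k))$ consist of the sections for
which this form is regular, and let $\N=\bigoplus_{k\geq0}\N_k$. This is a
finitely generated graded $\A$-module, because it is contained in the reflexive
hull of the module of relative $p$-forms on the normalization of $\A$. It is
flat over $V$, and $\N_k\otimes_VK=H^0(X,M(k))$. Let $N=\N/t\N$. Then
\begin{equation}\label{hf}
\dim N_k=h^0(X,M(k)),\qquad \dim\CC[\Delta]_k=h^0(X,\OO(k))
\qquad\mbox{for }k\gg0.
\end{equation}

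The kernel of the map $\tau\mapsto(\tau_F)_F$ on $\N$ is $t\N$. Since $M$ has
rank one, the forms $\tau_F$ on a given facet $F$ are proportional over
$\CC(x_F)$. They are not all zero: by (\ref{hf}), the multiplicity of $N$
equals the number of facets. By Lemma~\ref{limit}~(1) and unique
factorization, we can therefore write
$$\tau_F=f_F\,\sigma_F,\qquad f_F\in\CC[x_F],$$
where $\sigma_F$ does not depend on $\tau$, and the coefficients of $\sigma_F$
are homogeneous polynomials of some degree $e_F\geq0$, without a common factor.
We obtain an inclusion of graded $R$-modules
$$N\subseteq L=\bigoplus_F\CC[x_F](-e_F),$$
and $L/N$ has dimension at most $d-1$.

\smallskip
{\em Step 3: the Hilbert function in codimension one.} Let $G$ be an interior
ridge, contained in $F=G\cup\{i\}$ and $F'=G\cup\{j\}$. Both $\sigma_F|_G$ and
$\sigma_{F'}|_G$ are non-zero. The substitution in Lemma~\ref{limit}~(2) is
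invertible. So the pairs $(f_F|_G,f_{F'}|_G)$ which come from $N$ span a
subspace $W_G\subseteq\CC(x_G)^2$ that contains neither coordinate axis. In
particular $(L/N)_{P_G}\neq0$, and its length is at least two if $W_G=0$.

For a graded module $Q$ of dimension at most $d-1$, let $\mu(Q)$ be the
coefficient of $k^{d-2}/(d-2)!$ in its Hilbert polynomial. It is the sum of the
lengths of $Q$ at the primes of dimension $d-1$, weighted by their degrees. Let
$\iota$ be the number of interior ridges. Then $\mu(L/N)\geq\iota$, while
$\mu\bigl((\bigoplus_F\CC[x_F])/\CC[\Delta]\bigr)=\iota$. We now compare the
coefficients of $k^{d-2}$ in (\ref{hf}). By Riemann-Roch we find
$$M\cdot H^{d-2}=\iota-\mu(L/N)-\sum_Fe_F\leq0.$$
A pseudo-effective class has non-negative degree, and it has degree zero only
if it is numerically trivial. We conclude that $M$ is numerically trivial, that
$e_F=0$ for all $F$, and that each $W_G$ is a line.

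So the forms $\sigma_F$ have constant coefficients. We claim that the slope of
$W_G$ is constant too. By Lemma~\ref{limit}~(2), the coefficient of
$\omega_i\wedge\alpha$ in $\tau_F|_G$ is minus the coefficient of
$\omega_j\wedge\alpha$ in $\tau_{F'}|_G$, for every product $\alpha$ of forms
$\omega_g$ with $g\in G$. This proves the claim if $\omega_i$ occurs in
$\sigma_F$. If it does not, then $\omega_j$ does not occur in $\tau_{F'}|_G$.
Hence $\tau_F|_G=\tau_{F'}|_G$, and the claim follows again. Thus there are
constants $\lambda_{FF'}\in\CC^*$ such that $N$ is contained in
$$N'=\Bigl\{(f_F)\in\bigoplus_F\CC[x_F]\ \Big|\
f_F=\lambda_{FF'}f_{F'}\mbox{ on }\Aff^{F\cap F'}
\mbox{ for all adjacent }F,F'\Bigr\}.$$

\smallskip
{\em Step 4: the full Hilbert function.} The module $N'$ is $\ZZ^n$-graded. Its
component in a non-negative multidegree whose support is a face
$S\neq\emptyset$ is
$$\LL_S=\{(c_F)_{F\supseteq S}\mid c_F\in\CC,\ c_F=\lambda_{FF'}c_{F'}
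\mbox{ for all adjacent }F,F'\supseteq S\}.$$
The components whose support is not a face are zero. By Theorem~\ref{dubois}
the scheme $X_\Delta$ is Cohen-Macaulay, so the link of $S$ is a Cohen-Macaulay
complex. Hence any two facets containing $S$ are joined by a chain of adjacent
facets containing $S$. It follows that $\dim\LL_S\leq1$, and that a non-zero
element of $\LL_S$ has no zero entry. Therefore
$$\dim N_k\leq\dim N'_k\leq\dim\CC[\Delta]_k\qquad\mbox{for }k>0.$$
Since $M$ is numerically trivial, it has the same Hilbert polynomial as
$\OO_X$. By (\ref{hf}), both inequalities are equalities for $k\gg0$. So $N$
and $N'$ agree in large degrees, and $\dim\LL_S=1$ for {\em every} non-empty
face $S$.

The projections $\LL_S\to\LL_{S'}$, for $S\subseteq S'$, are then isomorphisms.
They define a local system $\LL$ of rank one on $\Delta$. The sheaf associated
to $N'$ is the line bundle on $X_\Delta$ which is trivial on the charts
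$x_v\neq0$ and has the transition constants of $\LL$. Let $\M$ be the sheaf on
$\Proj\A$ associated to $\N$. It is flat over $V$ and invertible on both
fibers, so it is a line bundle. Its generic fiber is $M$. Its special fiber
$\M_0$ satisfies
\begin{equation}\label{cech}
H^q(X_\Delta,\M_0^{\otimes m})=H^q(\Delta,\LL^{\otimes m})
\qquad\mbox{for all }q,m.
\end{equation}
This is the computation which proves Hochster's formula. The \v Cech complex
for the charts $x_v\neq0$ splits according to the multidegrees $a\in\ZZ^n$ with
$\sum_la_l=0$. For $a=0$ it is the simplicial cochain complex with coefficients
in $\LL^{\otimes m}$. If $a\neq0$, then $a$ has a negative entry, and also a
positive entry $a_v$. Inverting $x_v$ does not change the terms of multidegree
$a$, so that summand is exact.

\smallskip
{\em Step 5: conclusion.} Being numerically trivial, $M$ has a flat unitary
structure. The inclusion $M\subset\Omega_X^p$ is a non-zero element of
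$H^0(X,\Omega^p_X\otimes M^{-1})$. By Hodge symmetry, this space is conjugate
to $H^p(X,M)$. Semicontinuity and (\ref{cech}) give
$$H^p(\Delta,\LL)\neq0.$$

Let $B$ be an ample divisor on $Z$, and let $D$ be its pull-back to $X$. Then
$h^0(Z,mK_Z+B)\leq h^0(X,M^{\otimes m}(D))$ for $m\geq 0$. The right hand side
is bounded, since numerically trivial line bundles form a bounded family. By
Theorem~\ref{nakayama}, $Z$ has Kodaira dimension zero. Hence $M^{\otimes m}$
has a non-zero section for some $m>0$. By semicontinuity and (\ref{cech}), so
does $\LL^{\otimes m}$. Thus $\LL$ has finite order. It is therefore a direct
summand of the push-forward of the constant sheaf from a finite cyclic cover
$\Delta'$ of $\Delta$. We get $H^p(\Delta',\QQ)\neq0$, which together with
Step~1 completes the proof.
\end{proof}

\begin{cor}\label{criterion}
Let $X$ be a smoothing of a non-branching complex $\Delta$. The following are
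equivalent:
\begin{enumerate}
\item $X$ is rationally connected.
\item $H_1(\Delta,\ZZ)=0$, and $H^q(\Delta,\QQ)=0$ for all $q>0$.
\item $H^0(X,\Omega_X^{\otimes m})=0$ for all $m>0$.
\end{enumerate}
In particular, every smoothing of a ball is rationally connected.
\end{cor}

\begin{proof}
If (1) holds, then $\rho(\Delta)=0$. So $\Delta$ and all its connected finite
covers are $\QQ$-acyclic. Comparing Euler characteristics, each of these covers
has degree one. This gives (2). If (2) holds, then $\Delta$ has no non-trivial
connected cyclic cover. So $\rho(\Delta)=0$ by the last statement of
Theorem~\ref{smooth}, and (1) follows. It is well known that (1) implies (3),
see \cite[IV.3.8]{Ko96}. If (1) fails, then $Z$ has positive dimension and
Kodaira dimension zero. The pull-back of a non-zero pluricanonical form on $Z$
contradicts (3).
\end{proof}

\begin{rmks}
\begin{enumerate}
\item Rational connectedness is invariant under smooth deformations
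\cite[IV.3.11]{Ko96}. So condition (2) decides it for every smooth fiber of
$\X$.
\item The equivalence of (1) and (3) is Mumford's conjecture for this class of
varieties.
\item A shellable non-branching complex is a ball or a sphere~\cite{DK}. Hence
a smoothing of a vertex decomposable complex with a $G_1$ Stanley-Reisner ideal
is rationally connected, unless the complex is a sphere.
\end{enumerate}
\end{rmks}

\appendix

\section{Two examples}

The first example shows that the varieties of Theorem~\ref{gb} need not be
stably rational. It uses the method of Artin and Mumford~\cite{AM}, in the form
given by Colliot-Th\'el\`ene and Ojanguren~\cite{CTO}.

\begin{ex}
For $i=1,2$, let
$$g_i=(y-a_i)^2+s\,h_i(y)+s^2(y-b_i)^2,$$
where $a_1\neq a_2$, $b_1\neq b_2$, and $h_i$ is a general quadratic
polynomial. Set $s=(r-2)/(r+2)$, and let $X\subset\Aff^4$ be the hypersurface
$$u^2+ruv+v^2=(r+2)^4g_1g_2$$
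in the variables $r,y,u,v$. Give $u$ and $v$ the same large weight. Then the
initial term is $ruv$, so $X$ is rationally connected.

The threefold $X$ is birational to the conic over $\CC(s,y)$ attached to the
quaternion algebra $(s,g_1g_2)$. The polynomial $g_i$ defines a smooth curve
$C_i$ of genus one in $\PP^1\times\PP^1$. On $C_i$, the function $s$ has one
double zero and one double pole, so it is not a square. Thus $(s,g_i)$ is
ramified along $C_i$, and it is unramified along all other curves. The kernel
of $\Br\CC(s,y)\to\Br\CC(X)$ is generated by $(s,g_1g_2)$. Hence $(s,g_1)$ and
$(s,g_2)$ have the same image $\beta$, and $\beta\neq0$.

Consider a divisorial valuation of $\CC(X)$. If its center on
$\PP^1\times\PP^1$ is not contained in $C_1\cap C_2$, then one of the two
expressions for $\beta$ shows that $\beta$ is unramified. Otherwise the center
is a point at which $s\neq0,\infty$. Then $s$ is a unit with constant residue,
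so $\beta$ is unramified again. Therefore $X$ has a non-zero unramified Brauer
class, and it is not stably rational.
\end{ex}

The second example shows that in Theorem~\ref{gb} the $G_1$ hypothesis cannot
be dropped, nor replaced by vertex decomposability.

\begin{ex}
Let $z_1,z_2,z_3$ be variables, and let $z_4=-z_1-z_2-z_3$. The six quadrics
$p_{ij}=z_iz_j$, $i<j$, generate the second Veronese ring. Let $J$ be their
ideal of relations. Give weight $29$ to $p_{12}$ and $p_{34}$, and weight $30$
to the other four variables. The product of two distinct variables of weight
$30$ is congruent modulo $J$ to a multiple of $p_{12}$ or $p_{34}$. The
quotient by these six products has Hilbert series $(1+3T)/(1-T)^3$, as does the
Veronese ring. So they generate $in(J)$. Add variables $x$ and $y$ of weights
$40$ and $24$, and let
$$f=p_{12}p_{34}xy+c_1z_1^8+c_2z_2^8+c_3z_3^8+c_4x^3+c_5y^5+c_6,$$
where the $c_i$ are general and each $z_i^8$ is written as a quartic in the
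$p_{ij}$. The first term has weight $122$, and the others have weight at most
$120$. Since it is coprime to the generators of $in(J)$, the ideal $I=J+(f)$
has
$$in(I)=in(J)+(p_{12}p_{34}xy).$$
The associated complex is the join of four points with the boundary of a
tetrahedron. It is vertex decomposable, and some of its ridges lie in four
facets.

Regard $f$ as a Laurent polynomial in $z_1,z_2,z_3,x,y$. Its exponents lie in
the lattice dual to $\Lambda=\ZZ^5+\ZZ(\frac12,\frac12,\frac12,0,0)$. Up to
rescaling the variables, its coefficients are general, and its Newton polytope
has dimension five. So $f$ is non-degenerate in the sense of~\cite{Kh}, and it
defines an irreducible hypersurface in the torus. As $c_6\neq0$ and $I$ is
radical, $I$ is prime. We show that its variety is of general type, by the
criterion of Fine (see~\cite{Re}).

For $\nu\in\Lambda$, let $\psi(\nu)$ be the maximum of $\nu$ on the Newton
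polytope, and let $a(\nu)=\psi(\nu)-\sum_l\nu_l$. Set
$b=\max(\nu_1,\nu_2,\nu_3)\in\frac12\ZZ$ and $h=\max(8b,3\nu_4,5\nu_5,0)$. Then
$$a(\nu)\geq b\qquad\mbox{and}\qquad
a(\nu)\geq h-\lfloor h/3\rfloor-\lfloor h/5\rfloor-3b.$$
The first inequality gives $a(\nu)>1$ if $b\geq\frac32$. The second gives
$a(\nu)\geq2$ if $b=1$, since then $h\geq8$. It gives $a(\nu)\geq\frac32$ if
$b=\frac12$, since then $h\geq4$. It gives $a(\nu)\geq2$ if $b\leq0<h$, since
then $h\geq3$. In the remaining case all $\nu_l\leq0$, and
$a(\nu)=-\sum_l\nu_l\geq1$ for $\nu\neq0$.

Choose a smooth projective fan which refines the normal fan of the Newton
polytope, and let $D_\nu$ be the toric divisor with primitive outer normal
$\nu$. The closure of $\{f=0\}$ is smooth, and its canonical divisor is the
restriction of $\sum_\nu(\psi(\nu)-1)D_\nu$. By the inequalities above, the
polytope of this divisor contains $(1,1,1,1,1)+\varepsilon$ for all
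sufficiently small $\varepsilon\in\QQ^5_{\geq0}$. So the sections of a multiple
of the divisor embed the torus. Hence $I$ defines a fourfold of general type.
\end{ex}

\begin{thebibliography}{99}

\bibitem{AC} K. Altmann, J. A. Christophersen, Deforming Stanley-Reisner
schemes, Math. Ann. 348 (2010), 513--537.

\bibitem{AM} M. Artin, D. Mumford, Some elementary examples of unirational
varieties which are not rational, Proc. London Math. Soc. 25 (1972), 75--95.

\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, The
pseudo-effective cone of a compact K\"ahler manifold and varieties of negative
Kodaira dimension, J. Algebraic Geom. 22 (2013), 201--248.

\bibitem{CI} J. A. Christophersen, N. Ilten, Degenerations to unobstructed Fano
Stanley-Reisner schemes, Math. Z. 278 (2014), 131--148.

\bibitem{CTO} J.-L. Colliot-Th\'el\`ene, M. Ojanguren, Vari\'et\'es
unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford,
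Invent. Math. 97 (1989), 141--158.

\bibitem{CV} A. Conca, M. Varbaro, Square-free Gr\"obner degenerations, Invent.
Math. 221 (2020), 713--730.

\bibitem{CDV} A. Constantinescu, E. De Negri, M. Varbaro, Singularities and
radical initial ideals, Bull. London Math. Soc. 52 (2020), 674--686.

\bibitem{DK} G. Danaraj, V. Klee, Shellings of spheres and polytopes, Duke
Math. J. 41 (1974), 443--451.

\bibitem{dFKX} T. de Fernex, J. Koll\'ar, C. Xu, The dual complex of
singularities, Adv. Stud. Pure Math. 74 (2017), 103--129.

\bibitem{DB} P. Du Bois, Complexe de de Rham filtr\'e d'une vari\'et\'e
singuli\`ere, Bull. Soc. Math. France 109 (1981), 41--81.

\bibitem{Ei} D. Eisenbud, Commutative algebra with a view toward algebraic
geometry, Springer, 1995.

\bibitem{GMN} E. Gorla, J. C. Migliore, U. Nagel, Gr\"obner bases via linkage,
J. Algebra 384 (2013), 110--134.

\bibitem{GHS} T. Graber, J. Harris, J. Starr, Families of rationally connected
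varieties, J. Amer. Math. Soc. 16 (2003), 57--67.

\bibitem{HTVW} H. Huang, Y. Tarasova, M. Varbaro, E. Witt, Smooth Herzog
projective curves, preprint.

\bibitem{Kh} A. G. Khovanskii, Newton polyhedra and toroidal varieties, Funct.
Anal. Appl. 11 (1977), 289--296.

\bibitem{KM04} A. Knutson, E. Miller, Subword complexes in Coxeter groups, Adv.
Math. 184 (2004), 161--176.

\bibitem{KM05} A. Knutson, E. Miller, Gr\"obner geometry of Schubert
polynomials, Ann. of Math. 161 (2005), 1245--1318.

\bibitem{Ko96} J. Koll\'ar, Rational curves on algebraic varieties, Springer,
1996.

\bibitem{Ko15} J. Koll\'ar, How much of the Hilbert function do we really need
to know?, preprint, 2015.

\bibitem{KK} J. Koll\'ar, S. J. Kov\'acs, Log canonical singularities are Du
Bois, J. Amer. Math. Soc. 23 (2010), 791--813.

\bibitem{KX} J. Koll\'ar, C. Xu, The dual complex of Calabi-Yau pairs, Invent.
Math. 205 (2016), 527--557.

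\bibitem{MN} M. Musta\c t\u a, J. Nicaise, Weight functions on non-Archimedean
analytic spaces and the Kontsevich-Soibelman skeleton, Algebr. Geom. 2 (2015),
365--404.

\bibitem{Na} N. Nakayama, Zariski-decomposition and abundance, MSJ Memoirs 14,
Mathematical Society of Japan, 2004.

\bibitem{Ra} R. Ramkumar, Hodge theory and Gr\"obner degenerations,
arXiv:2610.34641.

\bibitem{Re} M. Reid, Young person's guide to canonical singularities, Proc.
Sympos. Pure Math. 46 (1987), 345--414.

\bibitem{Se} A. Seidenberg, Derivations and integral closure, Pacific J. Math.
16 (1966), 167--173.

\end{thebibliography}

\end{document}
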